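\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\def\SL{{\rm SL}}
\def\PGSp{{\rm PGSp}}
\def\FJ{{\rm FJ}}
\def\lead{{\rm lead}}
\def\size{{\rm size}}
\def\ord{{\rm ord}}

\title[Integrality of exceptional modular forms]{An exceptional Sturm bound and integrality of modular forms on $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Sturm bound, uniform in the prime, for cuspidal modular forms on the five quaternionic exceptional groups, at every level and in every discrete series weight. Combined with the algebraicity theorems of A.~Pollack, it shows that these spaces have bases whose Fourier coefficients are all algebraic integers (for $G_2$, in even weight at least $6$).
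\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be either $\Q$ or the Jordan algebra of $3\times 3$ hermitian matrices over a definite composition algebra over $\Q$, and put $n=\dim J$. Attached to $J$ is an adjoint group $G$ over $\Q$, of type $\mathbf G_2$, $\mathbf F_4$, $\mathbf E_6$, $\mathbf E_7$ or $\mathbf E_8$ according as $n=1,6,9,15$ or $27$. The group $G(\R)$ is the quaternionic real form. Its symmetric space has no invariant complex structure. Nevertheless, by the work of Gross--Wallach \cite{GW}, Gan--Gross--Savin \cite{GGS} and Pollack \cite{P1}, there is a space $S_\ell(K)$ of cuspidal modular forms of weight $\ell\geq 1$ and level $K\subset G(\A_f)$, and each $\varphi\in S_\ell(K)$ has Fourier coefficients
\[ A_\varphi(w,g)\in\C,\qquad w\in \Q\oplus J\oplus J\oplus \Q,\quad g\in G(\A_f). \]
For $\mathbf G_2$ in level one, the coefficients are indexed by totally real cubic rings.

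Gan and Savin \cite{GS} proved that a pole at $s=1$ of the Spin $L$-function of $\PGSp_6$ detects lifts from groups of type $\mathbf G_2$. They also showed that classical Siegel modular forms with such a pole come from the anisotropic form of $\mathbf G_2$. In that case both sides have an integral structure, supplied on one side by the moduli of abelian varieties and on the other by a finite set. For modular forms on the split $\mathbf G_2$ and on the larger groups $G$, neither source is available. Is there still an integral structure, visible in the Fourier coefficients? One needs it in order to reduce a Fourier expansion modulo a prime. In this paper we show that there is.

\begin{thm}\label{T:main}
Let $\ell>n$, and let $K$ be any open compact subgroup of $G(\A_f)$.
\begin{itemize}
\item[(a)] If the Fourier coefficients of $\varphi\in S_\ell(K)$ are algebraic, then they have a common denominator.
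\item[(b)] If $G$ has type $\mathbf G_2$, assume also that $\ell$ is even and at least $6$. Then $S_\ell(K)$ has a basis of forms all of whose Fourier coefficients are algebraic integers.
\end{itemize}
\end{thm}

The condition $\ell>n$ is exactly the range of the quaternionic discrete series. In the finitely many weights $\ell\leq n$ we fall short of this statement: there we control only those coefficients whose index is primitive, or boundedly divisible, at the prime in question (Theorem \ref{T:primitive}). The existence of a basis with \emph{algebraic} coefficients is a theorem of Pollack \cite{P2,P3}. We use it to pass from (a) to (b), and it accounts for the extra hypothesis on $\mathbf G_2$. Integrality was known for certain explicit forms, such as Eisenstein series and theta lifts \cite{G,GGS,P2,P4}.

The proof has three ingredients:
\begin{itemize}
\item[(1)] Fourier--Jacobi coefficients along a long root, which turn sums of the numbers $A_\varphi(w,g)$ into coefficients of elliptic modular forms.
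\item[(2)] A descent, based on roots of unity of small order and on Sturm's theorem \cite{St}. It replaces a coefficient by one with a smaller index, without decreasing its $p$-adic absolute value.
\item[(3)] The integrality of one Hecke operator at each prime, which takes care of imprimitive indices. Only here do we need $\ell>n$.
\end{itemize}

Let us describe the descent for $\mathbf G_2$. An index is a cubic $aZ^3+3bZ^2+3cZ+d$ with real roots, and we measure it by $T=b^2-ac$. For given $a\neq0$, $b$ and $c$, there are $O(1+T^{3/2}/a^2)$ values of $d$. Form the polynomial in $z$ which has the corresponding Fourier coefficients as its coefficients. Roots of unity of order prime to $p$ remain distinct modulo $p$, and the number of those of order at most $q$ grows like $q^2$. So the polynomial attains its Gauss norm at a root of unity of order $q\ll 1+T^{3/4}/|a|$. Its value there is a coefficient of a Fourier--Jacobi series of index about $aq$. Sturm's theorem now produces a coefficient of $\varphi$ which is $p$-adically at least as large as the original one, and whose index satisfies $T'\ll |a|+T^{3/4}$. After reduction theory has made $a$ small, this is a gain. No $p$-adic precision is lost, so the step can be repeated. The outcome is our main result:

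\begin{thm}\label{T:sturm}
Let $\ell>n$. There is a finite set $\Sigma$ of pairs $(w,g)$, depending only on $G$, $K$ and $\ell$, with the following property. For every prime $p$, every extension $|\cdot|_p$ of the $p$-adic absolute value to $\C$, and every $\varphi\in S_\ell(K)$,
\[ \sup_{(w,g)}|A_\varphi(w,g)|_p=\max_{(w,g)\in\Sigma}|A_\varphi(w,g)|_p . \]
\end{thm}

The idea of playing Fourier--Jacobi expansions against the symmetries of the Fourier coefficients comes from work on automatic convergence \cite{IPY,BR}, which Pollack \cite{P3} carried over to exceptional groups. Torsion points of order prime to $p$ were used by Richter and Raum \cite{RR} in their Sturm bound for Siegel modular forms. For (1) we follow the formalism of Ikeda \cite{Ik}; such coefficients on $\mathbf G_2$ were studied by Kim and Yamauchi \cite{KY}.

\section{Groups}

For the structure theory recalled in this section, see \cite{P1}.

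\subsection{Jordan algebra}
The algebra $J$ has a cubic norm $\det$, a quadratic adjoint $x\mapsto x^\#$ and a trace form $(x,y)$. For $J=\Q$ these are $x^3$, $x^2$ and $3xy$. Put $e=1$ if $J=\Q$, and $e={\rm diag}(1,0,0)$ otherwise. We have the Peirce decomposition
\[ J=\Q e\oplus J_{1/2}\oplus J_0 ,\]
where $J_0$ is the lower right $2\times2$ block. The last two summands vanish if $J=\Q$. If $n>1$ and $T\in J$ is positive definite, with block $T_0\in J_0$, then
\begin{equation}\label{E:hadamard} \det T\leq (T,e)\cdot{\det}_2 T_0 . \end{equation}

\subsection{Roots}
The group $G$ contains a split torus of rank two whose roots form a system of type $\mathbf G_2$. Let $L$ be its centralizer. Let $\alpha$ and $\beta$ be the short and the long simple root, and $\theta=3\alpha+2\beta$. The root group $U_\delta$ is parametrized, by a map $x_\delta$, by $\mathbb G_a$ if $\delta$ is long and by $J$ if $\delta$ is short. Put
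\[ B=L\prod_{\delta>0}U_\delta,\qquad M=\langle L,U_{\pm\alpha}\rangle,\qquad N=U_\beta U_{\alpha+\beta}U_{2\alpha+\beta}U_{3\alpha+\beta}U_\theta . \]
Then $P=MN$ is the Heisenberg parabolic subgroup. Let $B_M=B\cap M$, and let $\nu$ be the character by which $M$ acts on $U_\theta$. The determinant of $M$ on ${\rm Lie}\,N$ is $\nu^{n+2}$.

Let $W={\rm Hom}(N,\mathbb G_a)$. We write $w=(a,b,c,d)\in \Q\oplus J\oplus J\oplus\Q$ if the values of $w$ on $x_{3\alpha+\beta}(s)$, $x_{2\alpha+\beta}(s)$, $x_{\alpha+\beta}(s)$, $x_\beta(s)$ are $as$, $(b,s)$, $(c,s)$, $ds$. We also write $a=a(w)$. The group $P$ acts on $W$ from the right, through $M$. Put
\[ f_w(Z)=a\det Z+(b,Z^\#)+(c,Z)+d . \]
Then
\[ f_{w x_\alpha(X)}(Z)=f_w(Z+X),\qquad w\beta^\vee(t)=(a/t,\,b,\,tc,\,t^2d),\qquad w\theta^\vee(t)=tw . \]
There is a Weyl element $\sigma\in M(\Q)$ with $w\sigma=\pm(d,-c,b,-a)$.

\subsection{Covariants}
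Define
\begin{gather*}
\Delta(w)=(ad-(b,c))^2+4a\det c+4d\det b-4(b^\#,c^\#),\\
T(w)=b^\#-ac,\qquad h(w)=\det T(w).
\end{gather*}
The form $\Delta$ is a relative invariant of $M$, while $a(w)$ and $h(w)$ are relative invariants of $B$. The element $T(w)$ is unchanged by $U_\alpha$ and by $\beta^\vee$, and $L$ acts on it by similitudes of $\det$. If $a\neq 0$, we can make $b=0$ by an element of $U_\alpha$, and then
\begin{equation}\label{E:syzygy} 4h(w)=a^4d^2-a^2\Delta(w)\qquad(\text{for } b=0). \end{equation}

Let $\Omega$ be the set of $w\in W(\R)$ such that $\Delta(w)<0$ and $f_w(X+iY)\neq0$ whenever $Y>0$. It is stable under $M(\R)$.

For $w\in\Omega$ we have $T(w)>0$. This is clear if $J=\Q$, so let $n>1$. If $a\ne0$, we may assume that $b=0$ and that $c$ is diagonal. Take $Z$ diagonal and let $z_1\to i\infty$. By Hurwitz's theorem, $az_2z_3+c_1$ has no zeros with $z_2,z_3$ in the upper half plane, so $ac_1\leq0$. The same holds for $c_2$ and $c_3$, and $h(w)>0$ by \eqref{E:syzygy}. If $a=0$, then $b^\#\geq0$ by continuity, and on diagonalizing $b$ one sees that $\det b=0$ would force $\Delta(w)\geq 0$.

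In particular, $b$ is definite if $a=0$. By \eqref{E:syzygy},
\begin{equation}\label{E:abound} a(w)^2\,|\Delta(w)|\leq 4h(w)\qquad (w\in\Omega). \end{equation}

Let $Y\in J(\R)$ be a positive diagonal element, and put $X'=Y^{-1/2}XY^{-1/2}$ for any $X$. There is an element $t_Y\in L(\R)$ such that
\begin{equation}\label{E:torus}
\begin{gathered}
f_{wt_Y}(X)=(\det Y)^{1/2}f_w(X'),\qquad T(wt_Y)=T(w)',\\
h(wt_Yx_\alpha(X)\sigma)=\det Y\cdot h(wx_\alpha(X')\sigma).
\end{gathered}
\end{equation}
The $t_Y$ and $\theta^\vee(\R_{>0})$ generate the identity component of the real points of a maximal $\Q$-split torus of $M$.

\subsection{Jacobi group}\label{SS:jacobi}
Let $S_\beta$ be the $\SL_2$ attached to $\beta$, and let $S$ be the $\SL_2$ whose upper unipotent subgroup is $x_{\alpha+\beta}(\mathbb G_a e)$. Each meets the standard maximal compact subgroup $K_\infty\subset G(\R)$ in ${\rm SO}(2)$. Put
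\[ \cX=U_\alpha U_{-\beta},\qquad \cY=U_{2\alpha+\beta}U_\theta,\qquad H=\cX\,\cY\, U_{3\alpha+\beta}. \]
Then $H$ is a Heisenberg group with center $U_{3\alpha+\beta}$, polarized by the abelian groups $\cX$ and $\cY$. The groups $S$ and $U_{\alpha+\beta}$ normalize $H$ and fix its center. Moreover, $U_{\alpha+\beta}$ normalizes $\cY$, and $x_{\alpha+\beta}(J_0)$ commutes with $S$.

The diagonal torus $e^\vee$ of $S$ lies in $L$. On a vector $(a,0,c,d)$ it fixes $a$ and the $J_0$-component of $c$, and it has positive weights on $d$ and on the other components of $c$.

Let $L^-$ be the unipotent subgroup of $L$ on which $e^\vee$ has negative weights, and let $U=L^-\prod_{\delta>0}U_\delta$. This is a unipotent subgroup of $B$. The Lie algebra of $x_{\alpha+\beta}(J_{1/2})$ consists of highest weight vectors of weight one for $S$. Hence, for every $\gamma\in S$,
\begin{equation}\label{E:conj}
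\gamma^{-1}x_{\alpha+\beta}(J_{1/2})H\gamma\ \subset\ L^-U_{\alpha+\beta}H\ \subset\ U\cdot U_{-\beta}.
\end{equation}

\section{Modular forms}

\subsection{Fourier expansion}
Let $V_\ell$ be the $(2\ell+1)$-dimensional representation of the long root ${\rm SU}(2)$ factor of $K_\infty$. The space $S_\ell(K)$ consists of the $K_\infty$-equivariant cusp forms $\varphi:G(\Q)\backslash G(\A)/K\to V_\ell$ that are killed by the Schmid operator. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$, and write $[N]=N(\Q)\backslash N(\A)$. For $w\in W(\Q)$ put
\[ \varphi_w(g)=\int_{[N]}\varphi(ug)\,\psi(-w(u))\,du . \]
We use the following results of Pollack \cite{P1,P3}, which build on \cite{W}.

\begin{thm}\label{T:pollack}
Let $\varphi\in S_\ell(K)$. Then $\varphi_w=0$ unless $w\in\Omega$. For $w\in\Omega$, $g\in G(\A_f)$ and $g_\infty\in G(\R)$, we have $\varphi_w(gg_\infty)=C_w(g)\,\cW_w(g_\infty)$ with $C_w(g)\in\C$ and
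\[ \cW_w(umk)=e^{2\pi i w(u)}\,\nu(m)^\ell|\nu(m)|\;k^{-1}\mathcal K\big(f_{wm}(i\cdot 1)\big) \]
for $u\in N(\R)$, $m\in M(\R)$, $k\in K_\infty$. Here $\mathcal K:\C^\times\to V_\ell$ is a continuous, nowhere vanishing function which depends only on $\ell$ and tends to zero at infinity.
\end{thm}

The components of $\mathcal K$ are $K$-Bessel functions, but we shall not need this. If all $\varphi_w$ vanish, then $\varphi=0$, because every character of $[U_{3\alpha+\beta}U_\theta]$ is conjugate under $S_\beta(\Q)$ to one that is trivial on $U_\theta$.

\subsection{Normalized coefficients}
Fix an open subgroup $K_0=\prod K_{0,p}$ of $G(\A_f)$, where $K_{0,p}$ is a special maximal compact subgroup in good position with respect to $L$. Put $K_{M,p}=M(\Q_p)\cap K_{0,p}$. We may assume that $K=\prod K_p\subset K_0$. Write $g\in G(\A_f)$ as $u\,m(g)\,k$ with $u\in N(\A_f)$, $m(g)\in B_M(\A_f)$ and $k\in K_0$. The \emph{Fourier coefficients} of $\varphi$ are
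\[ A(w,g)=A_\varphi(w,g)=|\nu(m(g))|_{\A_f}^{-\ell-1}\,C_w(g). \]
The normalizing factor is a positive rational number, equal to $1$ on $K_0$. Its $p$-adic absolute value depends only on $g_pK_{0,p}$.

By a \emph{pair} we mean $(w,g)$ with $w\in\Omega\cap W(\Q)$ and $g\in G(\A_f)$. The group $P(\Q)$ acts on pairs by $(w,g)\gamma=(w\gamma,\gamma^{-1}g)$. For $\gamma\in M(\Q)$, Theorem \ref{T:pollack} and the identity $\varphi_w(\gamma\,\cdot)=\varphi_{w\gamma}$ give
\[ A(w\gamma,\gamma^{-1}g)={\rm sgn}(\nu(\gamma))^\ell A(w,g). \]
Elements of $N(\Q)$ change $A$ by roots of unity. So $|A|_p$ is constant on $P(\Q)$-orbits.

\subsection{Conventions}
From now on $p$ is a prime and $|\cdot|_p$ is an extension of the $p$-adic absolute value to $\C$. An object is called \emph{fixed} if it does not depend on $p$, on $|\cdot|_p$, on $\varphi$, or on the pair under discussion. All implied constants are fixed.

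If $g$ lies in a fixed compact set and $A(w,g)\neq0$, then $w$ lies in a fixed lattice. In that case $h(w)$, $\Delta(w)$ and the coordinates of $w$ and $T(w)$ lie in a fixed lattice of $\Q$, so those which are non-zero are $\gg1$ in absolute value.

By the finiteness of class numbers, there is a fixed compact set $\cC$ with $G(\A_f)=B(\Q)\cC$. A pair with $g$ in any other fixed compact set can be moved into $\cC$ by one of a fixed finite set of elements of $B(\Q)$. This changes $a(w)$ and $h(w)$ by bounded factors.

Put
\[ \lead(w,g)=|a(w\,m(g)_p)|_p,\qquad \size(w,g)=\max_{k\in K_{M,p}}|a(w\,m(g)_p\,k)|_p . \]
Both depend only on $w$ and $g_pK_{0,p}$. The first is invariant under $B(\Q)$ and the second under $P(\Q)$. Since $W$ is irreducible, $\size(\cdot,1)$ is a norm on $W(\Q_p)$. For almost all $p$ its unit ball is $W(\Z_p)$. For such $p$, the pairs of size one are those with index primitive at $p$.

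Fix numbers $0<\varepsilon_p\leq1$, equal to $1$ for almost all $p$. We call a pair \emph{admissible} if $\lead(w,g)\geq\varepsilon_p$. Until Section \ref{S:hecke}, the weight $\ell\geq1$ is arbitrary.

\section{Fourier--Jacobi coefficients}

Let $a<0$ be rational and let $c_0\in J_0$. Let $\omega$ be the Weil representation of $H(\A)\rtimes\tilde S(\A)$ with central character $x_{3\alpha+\beta}(z)\mapsto\psi(-az)$, where $\tilde S$ is the pull-back of the metaplectic cover. We realize it on Schwartz functions on $\cX(\A)$, so that $(\omega(x)\Phi)(1)=\Phi(x)$. The unipotent group $U_{\alpha+\beta}(\A)$ also acts, and the functional $\Phi\mapsto\Phi(1)$ is invariant under $\cY(\A)$ and $U_{\alpha+\beta}(\A)$.

Let $W(a,c_0)$ be the set of rational $w=(a,0,c,d)\in\Omega$ such that $c$ has $J_0$-component $c_0$. For these $w$ we have $c>0$. For $g\in G(\A_f)$ and a Schwartz function $\Phi$ on $\cX(\A_f)$, put
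\[ \FJ(g,\Phi)(\tau)=\sum_{w\in W(a,c_0)}I_w\,e^{2\pi i(c,e)\tau},\qquad I_w=\int_{\cX(\A_f)}C_w(xg)\Phi(x)\,dx . \]
The $w$ with $I_w\neq0$ lie in a lattice. By $c>0$ and \eqref{E:syzygy}, only finitely many of them have a given exponent $(c,e)$.

\begin{prop}\label{P:FJ}
There is a fixed $\kappa\in\frac12\Z$ such that $\FJ(g,\Phi)$ is a holomorphic modular form of weight $\kappa$ on a congruence subgroup. If $\gamma\in S(\Z)$ and $\tilde\gamma$ is a lift of $\gamma$ to $\tilde S(\A_f)$, then, up to a root of unity,
\[ \FJ(g,\Phi)|_\kappa\gamma=\FJ(\gamma^{-1}g,\ \omega(\tilde\gamma)^{-1}\Phi). \]
\end{prop}

\begin{proof}
We shall not evaluate any archimedean integral. Holomorphy will follow from the positivity of the frequencies, and the coefficients will be found by a limiting argument.

\emph{Choice of archimedean data.} Let $x=x_\alpha(X)x_{-\beta}(s)\in\cX(\R)$ and $\rho=(1+s^2)^{1/2}$. The Iwasawa decomposition in $S_\beta$ shows that $x\in N(\R)x_\alpha(X)\beta^\vee(1/\rho)K_\infty$. So the argument of $\mathcal K$ in $\cW_w(x)$ is $\rho^{-2}f_w(X+i\rho\cdot1)$. If $w\in\Omega$ and $a(w)=a$, then $z\mapsto f_w(X+z\cdot1)$ is a cubic with leading coefficient $a$ and real roots. Hence this argument has absolute value at least $|a|$. It follows that $\cW_w(x)$ extends to a bounded continuous function of $(w,x)$, where $w$ runs over the points of the closure of $\Omega$ with $a(w)=a$.

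We may assume that $W(a,c_0)$ is not empty. Put $s_y=e^\vee(y^{1/2})$. For every $w\in W(a,c_0)$, the vector $ws_y$ tends to the same point $w_0=(a,0,c_0,0)$ as $y\to0$. For $v\in V_\ell^*$ and a Schwartz function $\Phi_\infty$ on $\cX(\R)$, put
\[ \Lambda(w)=\int_{\cX(\R)}\langle \cW_w(x),v\rangle\,\Phi_\infty(x)\,dx . \]
By dominated convergence, $\Lambda(ws_y)\to\Lambda(w_0)$. Since $\cW_{w_0}(1)\neq0$, we can choose $v$ and $\Phi_\infty$ so that $\Lambda(w_0)\neq0$. By density, we can take both to be eigenvectors for the preimage of ${\rm SO}(2)$ in $\tilde S(\R)$.

\emph{Unfolding.} Let $\Theta$ be the theta function of $\Phi_\infty\otimes\Phi$. For $r\in\tilde S(\R)$ put
\[ F(r)=\int_{[J_0]}\int_{[H]}\langle\varphi(u\,x_{\alpha+\beta}(s)\,rg),v\rangle\ \Theta(u\,x_{\alpha+\beta}(s)\,r)\ \psi(-(c_0,s))\,du\,ds . \]
This function has uniform moderate growth, and it has a pure weight $k$ which does not depend on $(g,\Phi)$. Left translation by $\gamma\in S(\Q)$ replaces $(g,\Phi)$ by $(\gamma^{-1}g,\omega(\tilde\gamma)^{-1}\Phi)$, up to a sign depending on the lifts. In particular, $F$ is invariant under a congruence subgroup.

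Unfolding $\Theta$, and then expanding $\varphi$ along $N$, we obtain
\[ F(r)=\sum_{w\in W(a,c_0)}I_w\int_{\cX(\R)}\langle\cW_w(xr),v\rangle\,(\omega(r)\Phi_\infty)(x)\,dx . \]
Here we used that the term belonging to $w=(a,0,c,d)$ transforms under left translation by $x_{\alpha+\beta}(s)$ by the character $\psi((c,s))$. Thus $F$ and all its right derivatives have only strictly positive frequencies at the cusp $\infty$. This holds for all $(g,\Phi)$, so $F$ is cuspidal, and $F$ and its derivatives decrease rapidly \cite[I.2]{MW}.

Conjugating $x$ by $s_y$, we find
\begin{equation}\label{E:expansion}
F(x_{\alpha+\beta}(\xi e)s_y)=y^{\kappa/2}\sum_w I_w\,\Lambda(ws_y)\,e^{2\pi i(c,e)\xi},
\end{equation}
where $\kappa$ is defined by $t^\kappa=\nu(e^\vee(t))^{\ell+1}\det(e^\vee(t)|\cX)^{1/2}$ for $t>0$.

\emph{Near holomorphy.} We claim that a non-zero right derivative $F'$ of $F$, of pure weight $k'$, has $k'\geq0$. Let $E$ be the generator of the upper unipotent subgroup of $S(\R)$. Since the frequencies are positive, the mean of $-i(EF')\overline{F'}$ over each closed horocycle at $\infty$ is non-negative. These horocycles equidistribute \cite{Sa}, so $-i\langle EF',F'\rangle\geq0$ for the Petersson product. On the other hand, different weights are orthogonal, so $-i\langle EF',F'\rangle=\frac{k'}2\langle F',F'\rangle$. This proves the claim.

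Hence a power of the lowering operator kills $F$. Equivalently, the left side of \eqref{E:expansion} is a finite sum $\sum_{j\geq0}y^{k/2-j}F_j(\tau)$, where $\tau=\xi+iy$ and the $F_j$ are holomorphic. Compare the coefficients of each frequency, divide by $y^{\kappa/2}$, and let $y\to0$. With $j_0=(k-\kappa)/2$, we find that $F_j=0$ for $j>j_0$, and that
\[ \Lambda(w_0)\,\FJ(g,\Phi)=F_{j_0}, \]
where the right side means $0$ unless $j_0$ is a non-negative integer. Up to a non-zero constant, $F_{j_0}$ is the form of weight $\kappa$ obtained from $F$ by lowering $j_0$ times. So it inherits the growth and the transformation law of $F$.
\end{proof}

\section{Descent}

\subsection{Elliptic modular forms}
For a series $F=\sum_{t\geq0} c_te^{2\pi it\tau}$ put $\|F\|=\sup|c_t|_p$. If the supremum is attained, let $\ord F$ be the first exponent at which this happens. For series whose exponents have bounded denominators and whose suprema are attained, Gauss's lemma says that $\|\cdot\|$ is multiplicative and $\ord$ is additive.

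\begin{lemma}\label{L:sturm}
Let $F\neq0$ be a holomorphic modular form of weight $\kappa\in\frac12\Z$ on a congruence subgroup. Assume that $\Gamma(p^fN')$ acts on $F$ by scalars, where $p\nmid N'$. Then there is $\gamma\in\Gamma(p^f)$ with
\[ \big\|F|_\kappa\gamma\big\|=\|F\|\quad\text{and}\quad \ord(F|_\kappa\gamma)\leq\frac{\kappa}{12}\,[\SL_2(\Z):\Gamma(p^f)] . \]
\end{lemma}

The point is that the bound does not involve $N'$.

\begin{proof}
First consider an even weight $k$ and a level $\Gamma(N'')$. Let $R$ be the valuation ring of $\Q(\mu_{N''})$ for $|\cdot|_p$. The forms with coefficients in $R$ are a free $R$-module which spans the complex space, and a basis $F_i$ has linearly independent reductions. Hence $\|\sum z_iF_i\|=\max|z_i|_p$ for all $z_i\in\C$, and the supremum is attained. In the same way, the following two facts extend from $R$ to complex coefficients.
\begin{itemize}
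\item If $p^f$ is the exact power of $p$ in $N''$, then $\Gamma(p^f)$ preserves $\|\cdot\|$ \cite[VII.3.12]{DR}.
\item A non-zero form has $\ord\leq \frac k{12}[\SL_2(\Z):\Gamma(N'')]$ \cite{St}.
\end{itemize}
The supremum is also attained in the other weights. To see this, multiply by a power of $\sum_{j\in\Z} e^{2\pi ij^2\tau}$, which is a unit among integral power series.

Now choose $j$ such that $F^j$ has even weight and level $\Gamma(p^fN')$. The first fact gives $\|F|\gamma\|=\|F\|$ for all $\gamma\in\Gamma(p^f)$. Let $I=[\Gamma(p^f):\Gamma(p^fN')]$. The product of the $I$ translates $F^j|\gamma$ has weight $\kappa jI$ and level $\Gamma(p^f)$. Apply the second fact to this product and use the additivity of $\ord$.
\end{proof}

\subsection{The descent step}

\begin{prop}\label{P:descent}
Let $(w,g)$ be an admissible pair, with $g$ in a fixed compact set and $A(w,g)\neq0$. Put $h=h(w)$ and $\mu=|a(w)|+h^{1/4}$. Then there is an admissible pair $(w',g')$ with $g'\in\cC$ such that
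\[ |A(w',g')|_p\geq|A(w,g)|_p\qquad\text{and}\qquad h(w')\ll \mu h^{2/3}+\mu^3 . \]
\end{prop}

\begin{proof}
Put $\mathcal A=|A(w,g)|_p$. We write $\A_f^p\subset\A_f$ for the finite ad\`eles whose component at $p$ is zero.

\emph{Step 1: normalization.} Acting by $\theta^\vee(-1)$ if necessary, we may assume that $a=a(w)<0$. If $n>1$, we may also assume that
\begin{equation}\label{E:block} {\det}_2\,T(w)_0\ll h^{2/3}. \end{equation}
Indeed, by reduction theory for $L$ \cite{Bo1}, an element of $L(\Q)\cap K_0$, followed by an element of a fixed finite subset of $L(\Q)$, moves $T(w)$ into a Siegel set. There it is comparable with a diagonal matrix whose first entry is the largest. These moves preserve admissibility, keep $g$ in a fixed compact set, and change $a$ and $h$ by bounded factors.

\emph{Step 2: a root of unity of small order.} Let $X=b/a$ and $w x_\alpha(-X)=(a,0,c_1,d_1)$. The vectors $w_t=w+(0,0,0,t)$ with $A(w_t,g)\neq0$ have $t\in D^{-1}\Z$ for a fixed integer $D$. By \eqref{E:syzygy}, these $t$ lie in an interval of length $4h^{1/2}/a^2$. So
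\[ Q(z)=\sum_tA(w_t,g)\,z^{Dt} \]
is a power of $z$ times a polynomial of degree $O(h^{1/2}/a^2)$.

There are $\gg q^2$ roots of unity whose order is at most $q$ and prime to $p$, uniformly in $p$. The difference of any two of them is a $p$-adic unit, so their Vandermonde matrices are $p$-adically invertible. Hence $|Q(z)|_p\geq\mathcal A$ for some root of unity $z$ of order
\[ q\ll 1+h^{1/4}/|a|,\qquad p\nmid q . \]
Choose $\zeta\in\A_f^p\cap q^{-1}\hat\Z$ with $\psi(\zeta/D)=z$, and put $g_1=x_\alpha(X)x_\beta(\zeta)g$. Then $A((a,0,c_1,d_1+t),g_1)=\psi((d+t)\zeta)A(w_t,g)$. Therefore
\[ \Big|\sum_{d'}A((a,0,c_1,d'),g_1)\Big|_p\geq\mathcal A . \]

Let $q'\mid q$ be the denominator of $\zeta$. The Iwasawa decomposition in $S_\beta$ gives
\[ x_\beta(\zeta)\in U_{-\beta}(\A_f^p)\cdot\beta^\vee(1/q')\cdot S_\beta(\hat\Z), \]
where $\beta^\vee(1/q')$ is the rational element. So we can write $g_1=\beta^\vee(1/q')\,x\,g_2$, with $x\in\cX(\A_f^p)$ and $g_2\in x_\alpha(X/q')_p\,S_\beta(\hat\Z)\,g$. By admissibility, $X$ lies in a bounded subset of $J(\Q_p)$, which is $J(\Z_p)$ for almost all $p$. Hence $g_2$ lies in a fixed compact set.

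Put $a_2=q'a$ and $c_2=c_1/q'$. Acting by $\beta^\vee(1/q')$, we obtain
\begin{equation}\label{E:twisted}
\Big|\sum_{d'}A((a_2,0,c_2,d'),xg_2)\Big|_p\geq\mathcal A,\qquad |a_2|\ll\mu,\qquad -a_2c_2=T(w).
\end{equation}
We have changed $g_p$ only through the action of $B(\Q)$. So any pair with first coordinate $a_2$, and with $p$-component in $(g_2)_pK_p$, is admissible. In particular, $|a_2|_p$ is bounded above and below in terms of $p$ alone, and it equals $1$ for almost all $p$.

\emph{Step 3: a Fourier--Jacobi series.} Let $c_0$ be the $J_0$-component of $c_2$. For $s\in J_{1/2}(\A_f^p)$, left translation of $xg_2$ by $x_{\alpha+\beta}(s)$ multiplies the coefficient of $(a_2,0,c,d')$ by $\psi((c,s))$. Only finitely many $c\in c_2+J_{1/2}$ occur. They define distinct characters of a finite subquotient of $J_{1/2}(\A_f^p)$, whose order is prime to $p$. By Fourier inversion and \eqref{E:twisted}, there is an $s$ such that $g_3=x_{\alpha+\beta}(s)\,x\,g_2$ satisfies
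\begin{equation}\label{E:big}
\Big|\sum_{c\in c_2+J_{1/2}}\ \sum_{d'}A((a_2,0,c,d'),g_3)\Big|_p\geq\mathcal A .
\end{equation}

Let $K'=(g_2)_pK_p(g_2)_p^{-1}$. There are a lattice $\cX_p\subset\cX(\Q_p)$ and an integer $f\geq0$, depending only on $p$, with the following properties:
\begin{itemize}
\item $K'$ contains $\cX_p$ and the principal congruence subgroup $S(p^f)$ of $S(\Z_p)$;
\item the preimage of $S(p^f)$ in $\tilde S(\Q_p)$ acts by roots of unity on the characteristic function $\Phi_p$ of $\cX_p$, in the Weil representation attached to $a_2$.
\end{itemize}
This holds by smoothness, because $(g_2)_p$ and $a_2$ vary in compact subsets of $G(\Q_p)$ and $\Q_p^\times$. For almost all $p$ the data are unramified, and we take $\cX_p=\cX(\Z_p)$ and $f=0$. Thus $p^f\ll1$.

Give $\cX_p\times\prod_{r\neq p}\cX(\Z_r)$ volume one. Let $\Phi=\Phi_p\otimes\Phi^p$, where $\Phi^p$ is the characteristic function of an open subgroup of $\cX(\A_f^p)$ contained in $g_3Kg_3^{-1}$. The volume of this subgroup is a $p$-adic unit. Let $F$ be the series $\FJ(g_3,\Phi)$ attached to $(a_2,c_0)$, multiplied by the normalizing factor of $g_3$. Then $\|F\|\geq\mathcal A$ by \eqref{E:big}.

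\emph{Step 4: Sturm's bound.} By Proposition \ref{P:FJ}, Lemma \ref{L:sturm} applies to $F$. It gives $\gamma\in\Gamma(p^f)\subset S(\Z)$ such that $F|\gamma$ has a coefficient of exponent $O(1)$ and of absolute value at least $\mathcal A$.

The formula for $F|\gamma$ in Proposition \ref{P:FJ} involves $\omega(\tilde\gamma)^{-1}\Phi=\Phi_p\otimes\Phi'$. The function $\Phi'$ has $p$-integral values, since the formulas for the Weil representation at a prime $r\neq p$ involve only finite sums, roots of unity and powers of $r^{1/2}$. Moreover, $\gamma_p^{-1}(g_3)_p\in(g_2)_pK_p$. So the coefficient in question is a finite linear combination, with $p$-integral coefficients, of numbers $A(w',g_4)$, where
\[ w'=(a_2,0,c',d')\in W(a_2,c_0),\qquad (c',e)\ll1,\qquad g_4\in\cX(\A_f^p)\,\gamma^{-1}g_3 . \]
One of these satisfies $|A(w',g_4)|_p\geq\mathcal A$. The pair $(w',g_4)$ is admissible, by Step 2.

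We have $T(w')=-a_2c'$, so $(T(w'),e)\ll\mu$. If $n=1$, this gives $h(w')\ll\mu^3$. If $n>1$, then $T(w')_0=T(w)_0$, and \eqref{E:hadamard} and \eqref{E:block} give $h(w')\ll\mu h^{2/3}$.

\emph{Step 5: return to a compact set.} By \eqref{E:conj}, $g_4\in U(\A_f^p)\,U_{-\beta}(\A_f^p)\,\gamma^{-1}g_2$. Apply the Iwasawa decomposition in $S_\beta$, and then strong approximation in the unipotent group $U$. We find that $g_4=\delta g_5$, with $\delta\in\beta^\vee(\Q^\times)U(\Q)$ and $g_5$ in a fixed compact set. The element $\delta$ lies in $B(\Q)$ and does not change $h$. It remains to move the pair $(w'\delta,g_5)$ into $\cC$.
\end{proof}

\section{Primitive coefficients}

\subsection{Reduction theory}
Proposition \ref{P:descent} is a gain only if $|a(w)|$ is small compared with $h(w)^{1/3}$. Two lemmas will allow us to arrange this.

\begin{lemma}\label{L:reduction}
Let $g\in\cC$ and $A(w,g)\neq0$. Put $\lambda=|\Delta(w)|^{1/4}$. Then the $M(\Q)$-orbit of $(w,g)$ contains a pair $(w^*,g^*)$ such that $g^*$ lies in a fixed compact set and
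\[ w^*=\lambda\, w_1t_Y . \]
Here $w_1$ lies in a fixed compact subset of $\Omega$, and the diagonal entries of $Y$ satisfy $1\leq y_i\ll\lambda^2$.
\end{lemma}

\begin{proof}
The group $M(\R)$ has finitely many orbits on $\{\Delta\neq0\}$. By \cite{Bo1}, it is covered by the translates of a Siegel set under $M(\Q)\cap K_0$ times a finite subset of $M(\Q)$. The inverse of a Siegel set lies in the product of a compact set, $\theta^\vee(\R_{>0})$ and $\{t_Y:y_i\geq1\}$. This gives everything except the upper bound. By \eqref{E:torus}, the diagonal entries of $T(w^*)$ are $\asymp\lambda^2/y_i$. They are positive and lie in a fixed lattice, so they are $\gg1$.
\end{proof}

\begin{lemma}\label{L:frames}
Given a fixed compact subset of $G(\A_f)$, there are a fixed finite set $\Xi\subset J$ and a fixed integer $D\geq1$ with the following property. For every pair $(w,g)$ with $g$ in that subset, there is $X_0\in\Xi$ such that among any four consecutive integers $j$ there is one for which the pair
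\[ (w,g)\,x_\alpha(X_0+jD\cdot1)\,\sigma \]
satisfies $\lead=\size(w,g)$.
\end{lemma}

\begin{proof}
For $p$ outside a fixed finite set containing $2$ and $3$, and for integral $X$, the elements $g_p$ and $x_\alpha(X)\sigma$ lie in $K_{0,p}$. In this case $\lead((w,g)x_\alpha(X)\sigma)=|f_w(X)|_p$, and $\size(w,g)$ is the Gauss norm of the polynomial $f_w$. A non-zero polynomial of degree at most $3$ modulo $p$ is non-zero at some point $X_0$ with coordinates in $\{0,1,2,3\}$. Its restriction to a line through $X_0$ cannot vanish at four consecutive points. This proves the lemma for these $p$.

Let $p$ be one of the remaining primes. There are finitely many possibilities for $g_pK_{0,p}$. The function $\xi\mapsto\lead((w,g)\xi)$ makes sense on the compact space $M(\Q_p)/B_M(\Q_p)$. At $\xi=m(g)_pk$, with $k\in K_{M,p}$, its value is $|a(w\,m(g)_pk)|_p$. So its maximum is $\size(w,g)$. There is an open subgroup of $K_{M,p}$ which moves every vector of $W(\Q_p)$ by at most $1/p$ times its norm. The set of $k$ at which the maximum is attained is stable under left multiplication by this subgroup. Hence the maximum is attained on a ball whose radius does not depend on $w$.

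The points $x_\alpha(X)\sigma$ with $X\in J$ are dense, so finitely many of them meet every ball of that radius. Add these $X$ to $\Xi$, and take $D$ divisible by a sufficiently high power of $p$.
\end{proof}

\subsection{The bound for primitive coefficients}

\begin{thm}\label{T:primitive}
Let $\ell\geq1$, and let the numbers $\varepsilon_p$ be as above. There is a fixed finite set $\Sigma$ of pairs such that
\[ |A_\varphi(w,g)|_p\leq\max_\Sigma|A_\varphi|_p \]
for all $p$ and $|\cdot|_p$, all $\varphi\in S_\ell(K)$, and all pairs with $\size(w,g)\geq\varepsilon_p$.
\end{thm}

\begin{proof}
Let $\mathcal A>0$ be the absolute value of the coefficient of a pair of size at least $\varepsilon_p$. By Lemma \ref{L:frames}, there are admissible pairs $(w,g)$ with $g\in\cC$ and $|A(w,g)|_p\geq\mathcal A$. Choose one for which $h=h(w)$ is minimal. Let $\lambda$, $(w^*,g^*)$, $w_1$ and $Y$ be as in Lemma \ref{L:reduction}.

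It suffices to prove that $\lambda\ll1$. For then $w^*$ is a bounded element of a fixed lattice, and there are only finitely many possibilities for $w^*$ and $g^*K$.

Apply Lemma \ref{L:frames} to $(w^*,g^*)$. Put $X_j=X_0+jD\cdot1$ and $v_j=w^*x_\alpha(X_j)\sigma$. The corresponding pairs have their second components in a fixed compact set, and among any four consecutive ones there is an admissible pair. The function $X\mapsto h(w_1x_\alpha(X)\sigma)$ is a polynomial of degree at most $12$ with bounded coefficients. So \eqref{E:torus} gives
\begin{equation}\label{E:frames}
|a(v_j)|=\lambda(\det Y)^{1/2}|f_{w_1}(X_j')|,\qquad h(v_j)\ll\lambda^6\det Y\,(1+|X'_j|)^{12}.
\end{equation}
Taking $j$ bounded, and using the minimality of $h$, we get
\begin{equation}\label{E:hbound} h\ll\lambda^6\det Y\ll\lambda^{12}. \end{equation}
Put $\eta=1/20$. There are two cases.

\emph{Case 1: $h\leq\lambda^{12-\eta}$.} By \eqref{E:abound}, $|a(w)|\ll h^{1/2}\lambda^{-2}\leq h^{1/3-\epsilon}$, where
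\[ 0<\epsilon=\frac2{12-\eta}-\frac16<\frac1{12}. \]
Proposition \ref{P:descent} and the minimality of $h$ give $h\ll h^{1-\epsilon}$. So $h\ll1$. Since $a(w)\neq0$, \eqref{E:abound} gives $\lambda\ll1$.

\emph{Case 2: $h>\lambda^{12-\eta}$.} By \eqref{E:hbound}, $\det Y\gg\lambda^{6-\eta}$. Hence $\lambda^{2-\eta}\ll y_i\ll\lambda^2$ for all $i$.

Consider the polynomial $j\mapsto f_{w^*}(X_j)$. Its roots are real, because $w^*\in\Omega$. Its degree is $2$ or $3$, because the coordinate $b$ of $w^*$ is definite if $a(w^*)=0$. Its coefficients lie in a fixed lattice, and its constant term is $O(\lambda^4)$ by \eqref{E:frames}. So it has a real root $j_0\ll\lambda^2$.

Choose an integer $j=j_0+O(1)$ that gives an admissible pair. Then $|X_j'|\ll\lambda^\eta$ and $|X'_j-X'_{j_0}|\ll\lambda^{\eta-2}$. Since $f_{w_1}(X'_{j_0})=0$, the mean value theorem gives $f_{w_1}(X_j')\ll\lambda^{3\eta-2}$. By \eqref{E:frames},
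\[ |a(v_j)|\ll\lambda^{2+3\eta},\qquad h(v_j)\ll\lambda^{12+12\eta}. \]
We apply Proposition \ref{P:descent} to this pair, with $\mu\ll\lambda^{3+3\eta}$. By the minimality of $h$,
\[ \lambda^{12-\eta}<h\ll\lambda^{11+11\eta}. \]
As $12\eta<1$, we conclude again that $\lambda\ll1$.
\end{proof}

\section{Hecke operators}\label{S:hecke}

In this section $\ell>n$. We put $\ell'=\ell-n-1\geq0$ and $t=\theta^\vee(p)\in G(\Q_p)$. The element $t$ is central in $M(\Q_p)$, acts on $W$ by $p$, and has $\nu(t)=p^2$. For an open compact subgroup $K'_p\subset G(\Q_p)$, let
\[ T_p=p^{2\ell'}\,[K'_p\,t\,K'_p] . \]

\subsection{Eigenvalues}
Let $E$ be the rational representation of $G$ with highest weight $\ell'\theta$.

\begin{lemma}\label{L:eigen}
Assume that $K_p'$ stabilizes a lattice in $E(\Q_p)$ which is a sum of weight spaces for $\theta^\vee$. Then the eigenvalues of $T_p$ on $S_\ell(K'_pK^p)$ are algebraic integers.
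\end{lemma}

\begin{proof}
For $\ell>n$, cuspidal modular forms of weight $\ell$ are the same as homomorphisms to the space of cusp forms from the quaternionic discrete series with minimal $K_\infty$-type $V_\ell$ \cite{GW,P1}. This representation has the infinitesimal character of $E$, and so it has cohomology with coefficients in $E$. Cuspidal cohomology injects into ordinary cohomology \cite{Bo2}. Hence $S_\ell(K_p'K^p)$ embeds, as a Hecke module, into the cohomology of the locally symmetric space with coefficients in $E$. The weights of $\theta^\vee$ on $E$ lie between $-2\ell'$ and $2\ell'$. So $p^{2\ell'}t^{\pm1}$ preserves the lattice, and $T_p$ preserves the image of the integral cohomology.
\end{proof}

\subsection{An arbitrary prime}

\begin{lemma}\label{L:each}
For every $p$ there is $\varepsilon>0$ with the following property. For every $\varphi\in S_\ell(K)$ and every $|\cdot|_p$, each $|A_\varphi(w,g)|_p$ is at most the absolute value of the coefficient of some pair of size at least $\varepsilon$.
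\end{lemma}

\begin{proof}
Choose $K'_p\subset K_p$ normal in $K_{0,p}$, small enough for Lemma \ref{L:eigen}, and with an Iwahori factorization relative to $P$ \cite[1.4.4]{Ca}. Put $N'=N(\Q_p)\cap K_p'$. Then $K'_ptK_p'$ is the union of the $p^{2n+4}$ cosets $utK'_p$ with $u\in N'/tN't^{-1}$.

Let $m\in M(\Q_p)$ be such that $\psi\circ(wm)$ is trivial on $N'$. The same then holds for $mt$. Since $2\ell'+2n+4=2(\ell+1)$, we have
\begin{equation}\label{E:U} A_{T_p\varphi'}(w,mg^p)=A_{\varphi'}(w,mtg^p) \end{equation}
for all $\varphi'\in S_\ell(K'_pK^p)$ and $g^p\in G(\A_f^p)$.

Now let $A_\varphi(w,g)\neq0$. We may assume that $g=mt^jkg^p$ with $k\in K_{0,p}$, with $m$ as above, and with $j\geq0$ as large as possible. Then $\size(w,m)$ is bounded below in terms of $N'$. Let $\varphi'$ be the right translate of $\varphi$ by $k$. By \eqref{E:U} and Lemma \ref{L:eigen}, the sequence $i\mapsto A_\varphi(w,mt^ikg^p)$ satisfies a monic linear recurrence whose coefficients are algebraic integers. Its order is $s=\dim S_\ell(K'_pK^p)$. So each term is bounded by one of the first $s$ terms, and these belong to pairs of size at least $p^{-s}\size(w,m)$.
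\end{proof}

Together with Theorem \ref{T:primitive}, this shows that $\sup|A_\varphi|_p$ is finite for every $p$.

\subsection{Almost all primes}

\begin{lemma}\label{L:most}
For $p$ outside a fixed finite set, the supremum of $|A_\varphi|_p$ over all pairs equals its supremum over the pairs of size one.
\end{lemma}

\begin{proof}
Call a prime $r$ good if $K_r=K_{0,r}$ is hyperspecial and compatible with the integral structures on $N$, $W$ and $E$. Almost all primes are good. The operators $T_r$ for good $r$ are self-adjoint and commute. Let $\chi_i$ be their distinct systems of eigenvalues on $S_\ell(K)$, and let $\pi_i$ be the corresponding projectors. By Lemma \ref{L:eigen}, the $\pi_i$ are polynomials with algebraic coefficients in finitely many of the $T_r$. We exclude these primes $r$, the primes at which the coefficients are not integral, and the primes that are not good. For the remaining $p$,
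\[ T_p=\sum_i\chi_i(T_p)\,\pi_i \]
acts on $S_\ell(K)$ as a $p$-integral combination of translations by elements of $G(\A_f^p)$.

Let $\mathcal A_i$ be the supremum of $|A_\varphi|_p$ over the pairs of size $p^{-i}$, and let $\mathcal A<\infty$ be the supremum over all pairs. We have $\mathcal A_i=0$ for $i<0$. Let $g=m_0g^p$ with $m_0\in M(\Q_p)$, and suppose that $\size(w,g)=p^{-i}$ with $i\geq0$. By the above,
\begin{equation}\label{E:Tp} |A_{T_p\varphi}(w,g)|_p\leq\mathcal A_i . \end{equation}

We compute the same coefficient from the cosets $umK_p\subset K_ptK_p$, where $u\in N(\Q_p)$ and $m\in M(\Q_p)$. Write $m\in K_{M,p}\,z(p)\,K_{M,p}$ for a cocharacter $z$. By \cite[4.4.4]{BT}, $z$ lies in the coroot lattice and in the convex hull of the Weyl orbit of $\theta^\vee$. Since $\theta^\vee$ is a shortest vector of that lattice, $z$ is either $0$ or the coroot of a long root.

Let $j=\langle\theta,z\rangle\leq2$. The weights of $z$ on ${\rm Lie}\,N$ have sum $j(n+2)$. Let $-v$ be the sum of the negative ones. Considering $U_\theta$ and $N/U_\theta$ separately, we see that the $N(\Z_p)$-orbit of $umK_p$ has cardinality divisible by $p^{j(n+2)+v}$. All cosets in this orbit make the same contribution, because $i\geq0$. After normalization, the orbit contributes to $A_{T_p\varphi}(w,g)$ an algebraic integer times
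\[ p^{\,2\ell'+j(n+2)+v-j(\ell+1)}A_\varphi(w,gm)=p^{\,(2-j)\ell'+v}A_\varphi(w,gm). \]
There are three kinds of terms.
\begin{itemize}
\item If $z=\theta^\vee$, there is a single orbit $N(\Z_p)tK_p$, by \cite[4.4.4]{BT}. It contributes exactly $A_\varphi(w,gt)$.
\item If $z=0$, the contribution has absolute value at most $\mathcal A_i$.
\item In all other cases $v\geq1$. For $j=1$ and $z=\delta^\vee$, the root $\theta-\delta$ has weight $-1$. For $j\leq0$, the weights are not all zero and their sum is not positive. So the contribution has absolute value at most $\mathcal A/p$.
\end{itemize}
Up to multiplication of its second component by $N(\Q_p)$ and $K_p$, every pair of size $p^{-i-1}$ is of the form $(w,gt)$. Comparing with \eqref{E:Tp}, we get $\mathcal A_{i+1}\leq\max(\mathcal A_i,\mathcal A/p)$. By induction, $\mathcal A\leq\max(\mathcal A_0,\mathcal A/p)$, and so $\mathcal A=\mathcal A_0$.
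\end{proof}

\section{Sturm bound and consequences}

We keep the assumption $\ell>n$, and prove the theorems of the introduction.

\subsection{The Sturm bound}
We restate Theorem \ref{T:sturm}.

\begin{thm}\label{T:sturm2}
There is a fixed finite set $\Sigma$ of pairs such that
\[ \sup|A_\varphi|_p=\max_\Sigma|A_\varphi|_p \]
for all $\varphi\in S_\ell(K)$, all primes $p$ and all extensions $|\cdot|_p$.
\end{thm}

\begin{proof}
For the finitely many primes excluded in Lemma \ref{L:most}, let $\varepsilon_p\leq 1$ be given by Lemma \ref{L:each}. For the other primes, let $\varepsilon_p=1$. Then, for every $p$, the supremum over all pairs equals the supremum over the pairs of size at least $\varepsilon_p$. Now apply Theorem \ref{T:primitive}.
\end{proof}

\subsection{Integrality}
A complex number $z$ lies in the ring $\bar\Z$ of algebraic integers if and only if $|z|_p\leq1$ for all $p$ and all extensions $|\cdot|_p$. So Theorem \ref{T:sturm2} has the following consequence.

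\begin{cor}\label{C:integral}
If the coefficients of $\varphi\in S_\ell(K)$ on $\Sigma$ lie in $\bar\Z$, then all its Fourier coefficients lie in $\bar\Z$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{T:main}]
For (a), clear the denominators of the finitely many coefficients on $\Sigma$ and apply Corollary \ref{C:integral}.

For (b), it suffices by (a) to have a basis with algebraic Fourier coefficients. Pollack proved that the cuspidal modular forms of weight $\ell$ are spanned by such forms: in \cite{P2} for $\mathbf G_2$ and even $\ell\geq6$, and in \cite{P3} for $\mathbf F_4$, $\mathbf E_6$, $\mathbf E_7$ and $\mathbf E_8$. Averaging over $K$ gives the statement in level $K$.
\end{proof}

It does not matter here whether Pollack's theorem is stated for $G$ or for its simply connected cover. A form on $G$ amounts to finitely many forms on the cover, subject to invariance under $M(\Q)$, and this invariance is a system of linear relations with algebraic coefficients among the Fourier coefficients.

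\subsection{Congruences}
Let $S_\ell(K,\bar\Z)$ be the module of forms whose Fourier coefficients all lie in $\bar\Z$.

\begin{cor}
Under the hypotheses of Theorem \ref{T:main}(b), the following hold.
\begin{itemize}
\item[(i)] The module $S_\ell(K,\bar\Z)$ is free over $\bar\Z$, of rank $\dim S_\ell(K)$.
\item[(ii)] Two of its elements are congruent modulo an ideal of $\bar\Z$ as soon as their coefficients on $\Sigma$ are.
\item[(iii)] Let $\mathfrak p$ be a maximal ideal of $\bar\Z$ whose residue characteristic $p$ lies outside a finite set depending only on $G$, $K$ and $\ell$. An element of $S_\ell(K,\bar\Z)$ which is non-zero modulo $\mathfrak p$ has a coefficient outside $\mathfrak p$ whose index is primitive at $p$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{T:sturm2}, restriction to $\Sigma$ embeds $S_\ell(K)$ into $\C^\Sigma$. By Theorem \ref{T:main}, the image is defined over a number field, and by Corollary \ref{C:integral} its intersection with $\bar\Z^\Sigma$ is $S_\ell(K,\bar\Z)$. This intersection is the extension of scalars of a direct summand over the integers of that number field. It is free, because finitely generated ideals of $\bar\Z$ are principal. This proves (i).

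For (ii), suppose that the two forms are distinct. Divide their difference by a generator of the ideal spanned by its coefficients on $\Sigma$, and apply Corollary \ref{C:integral}.

For (iii), such a form has $\sup|A_\varphi|_p=1$. The supremum is attained, by Theorem \ref{T:sturm2}. The inequalities in the proof of Lemma \ref{L:most} come from finite sums. So they show that a unit coefficient of size $p^{-i-1}$ forces a unit coefficient of size $p^{-i}$, for every $i\geq0$.
\end{proof}

\begin{thebibliography}{GGS}

\bibitem[Bo1]{Bo1} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bo2]{Bo2} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[BR]{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

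\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[DR]{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in: Lecture Notes in Math. 349, Springer, 1973.

\bibitem[G]{G} W. T. Gan, \emph{A Siegel--Weil formula for exceptional groups}, J. reine angew. Math. 528 (2000).

\bibitem[GGS]{GGS} W. T. Gan, B. Gross and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. 115 (2002).

\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{An exceptional Siegel--Weil formula and poles of the Spin $L$-function of $\PGSp_6$}, Compos. Math. 156 (2020).

\bibitem[GW]{GW} B. Gross and N. Wallach, \emph{On quaternionic discrete series representations, and their continuations}, J. reine angew. Math. 481 (1996).

\bibitem[IPY]{IPY} T. Ibukiyama, C. Poor and D. Yuen, \emph{Jacobi forms that characterize paramodular forms}, Abh. Math. Semin. Univ. Hambg. 83 (2013).

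\bibitem[Ik]{Ik} T. Ikeda, \emph{On the theory of Jacobi forms and Fourier--Jacobi coefficients of Eisenstein series}, J. Math. Kyoto Univ. 34 (1994).

\bibitem[KY]{KY} H. Kim and T. Yamauchi, \emph{On the Fourier expansion of Gan--Gurevich lifts on the exceptional group of type $G_2$}, preprint.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[P1]{P1} A. Pollack, \emph{The Fourier expansion of modular forms on quaternionic exceptional groups}, Duke Math. J. 169 (2020).

\bibitem[P2]{P2} A. Pollack, \emph{Exceptional theta functions and arithmeticity of modular forms on $G_2$}, arXiv preprint, 2022.

\bibitem[P3]{P3} A. Pollack, \emph{Automatic convergence and arithmeticity of modular forms on exceptional groups}, arXiv preprint, 2024.

\bibitem[P4]{P4} A. Pollack, \emph{A quaternionic Saito--Kurokawa lift and cusp forms on $G_2$}, Algebra Number Theory 15 (2021).

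\bibitem[RR]{RR} O. Richter and M. Westerholt-Raum, \emph{Sturm bounds for Siegel modular forms}, Res. Number Theory 1 (2015).

\bibitem[Sa]{Sa} P. Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[St]{St} J. Sturm, \emph{On the congruence of modular forms}, in: Lecture Notes in Math. 1240, Springer, 1987.

\bibitem[W]{W} N. Wallach, \emph{Generalized Whittaker vectors for holomorphic and quaternionic representations}, Comment. Math. Helv. 78 (2003).

\end{thebibliography}

\end{document}
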